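\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\slie}{\mathfrak{sl}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
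\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1.}\enspace}

\begin{document}
\begin{center}
{\LARGE\bfseries Commuting tuples in lattices of matrices\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip\noindent\textbf{Abstract.}\enspace
For all $n\ge3$ and $k\ge3$ we prove an asymptotic formula, with a power saving, for the number of
$k$-tuples of pairwise commuting $n\times n$ matrices taken from a rational lattice and a dilated convex
body $HB$. The order of growth is
\[
 H^{\,k+\max\{n^2-1,\;k\lfloor n^2/4\rfloor\}},
\]
and the origin of the main term changes at $k=4$. Almost all commuting triples are proportional modulo
scalars. For $k\ge5$ almost all tuples lie in a commutative subalgebra of maximal dimension.
For $k=4$ the second family dominates when $n$ is even, and both contribute when $n$ is odd.
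We count one generic member of a tuple arithmetically, at half the dimension of its conjugacy class.
The other members are controlled by a dimension inequality in the centralizer of a nilpotent matrix.

\medskip\noindent\textbf{Keywords}\quad Commuting matrices $\cdot$ Integral points $\cdot$
Commutative subalgebras $\cdot$ Nilpotent orbits

\smallskip\noindent\textbf{Mathematics Subject Classification (2020)}\quad
11D45 $\cdot$ 11H06 $\cdot$ 15A27 $\cdot$ 15B36

\section{Introduction}
Fix $n\ge3$ and $k\ge3$. For a full lattice $\Lambda\subset M_n(\Q)$ and a compact convex body
$B\subset M_n(\R)$ having $0$ as an interior point, put
\[
 N^{(k)}_{\Lambda,B}(H)=\#\{(X_1,\dots,X_k)\in(\Lambda\cap HB)^k:\ [X_a,X_b]=0\text{ for all }a,b\}.
\]
Write $d=n^2-1$ and $\alpha=\lfloor n^2/4\rfloor$. Two linear constructions compete for these tuples.
The first takes the matrices proportional modulo scalars. A slope
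$\ell=[u_1:\dots:u_k]\in\PP^{k-1}(\Q)$ defines the space
\[
 V_\ell=\{(u_aX+c_aI)_{a\le k}:\ X\in\slie_n(\Q),\ c_a\in\Q\},\qquad\dim V_\ell=k+d.
\]
The second takes all the matrices from one large commutative algebra. For a subspace $W\subset\Q^n$ let
$\fa_W=\{X:\im X\subset W\subset\ker X\}$. If $n\ge4$, let $\mathfrak A$ be the set of $\fa_W$ with
$\dim W=\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. If $n=3$, let $\mathfrak A$ be the set of all commutative
planes in $\slie_3(\Q)$. By Schur's theorem~\cite{Schur}, $\mathfrak A$ consists of the commutative subspaces of
$\slie_n(\Q)$ of the largest dimension, which is $\alpha$. Each $\fa\in\mathfrak A$ defines the space
\[
 V_\fa=(\Q I+\fa)^k,\qquad\dim V_\fa=k+k\alpha .
\]
Put $E_0=\max(d,k\alpha)$ and $E=k+E_0$, and let $\mathscr V$ be the set of those $V_\ell$ and $V_\fa$ which have
dimension $E$. Explicitly,
\[
 \mathscr V=\begin{cases}
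 \{V_\ell\},&k=3,\\
 \{V_\ell\}\cup\{V_\fa\},&k=4\text{ and $n$ odd},\\
 \{V_\fa\},&k=4\text{ and $n$ even, or }k\ge5.
 \end{cases}
\]
For $V\in\mathscr V$, normalize Lebesgue measure $\mu_V$ on $V_\R$ so that $\Lambda^k\cap V$ has covolume one.

\begin{theorem}\label{th:main}
For all $n\ge3$ and $k\ge3$ there is $\eta=\eta(n,k)>0$ such that, for $H\ge2$,
\[
 N^{(k)}_{\Lambda,B}(H)=C^{(k)}_{\Lambda,B}H^E+O_{\Lambda,B,k}(H^{E-\eta}).
\]
The constant is given by the convergent series of positive terms
\begin{equation}\label{eq:coefficient}
 C^{(k)}_{\Lambda,B}=\sum_{V\in\mathscr V}\mu_V(B^k\cap V_\R).
\end{equation}
Only $O(H^{E-\eta})$ of the tuples lie in no member of $\mathscr V$.
\end{theorem}
\begin{remark}
For $n\ge4$ and $k\ge5$, it follows that almost every commuting tuple has scalars $c_a$ with
$(X_a-c_aI)(X_b-c_bI)=0$ for all $a,b$. Simultaneously diagonalizable tuples then have density zero,
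whereas they have density one among triples.
\end{remark}

For triples in the entry box the series can be summed. Put $L=2\lfloor H\rfloor+1$.
\begin{corollary}\label{cor:triples}
For $n\ge3$, the number of commuting triples in $M_n(\Z)$ with entries in $[-H,H]$ is
\[
 \left(\frac{3(n^2+7n+16)\,\zeta(n^2-3)}{(n+1)(n+2)\,\zeta(n^2-1)}+\frac6{(n+1)(n+2)}\right)L^{n^2+2}
 +O_n(H^{n^2+2-\eta}).
\]
\end{corollary}
Beyond the transition the constant is a value of the height zeta function of a Grassmannian.
For a rational subspace $W\subset\Q^m$, let $\hgt(W)$ be the Euclidean covolume of $W\cap\Z^m$.
Let $\omega_m$ be the volume of the unit ball in $\R^m$.
\begin{corollary}\label{cor:ball}
Let $n\ge4$, and suppose that $k\ge5$, or that $k=4$ and $n$ is even. The number of commuting
$k$-tuples in $M_n(\Z)$ whose members have Frobenius norm at most $H$ is
\[
 \Big(\frac{\omega_{\alpha+1}}{\sqrt n}\Big)^{k}\sum_W\hgt(W)^{-nk}\;H^{k(\alpha+1)}
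 +O_{n,k}(H^{k(\alpha+1)-\eta}),
\]
where $W$ runs over the subspaces of $\Q^n$ of dimension $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$.
\end{corollary}

Earlier work concerns $k=2$. Browning, Sawin and Wang~\cite{BSW} proved the bound
$O(H^{n^2+2-2/(n+1)})$ for pairs and predicted the exponent $n^2+1$. Chapman and Mudgal~\cite{CM}
confirmed this for $n=2,3$. Luo, Song and Zeng~\cite{LSZ} then obtained the asymptotic formula for pairs in every
reductive Lie algebra. Our description of the constant by section volumes follows theirs.
We know of no earlier determination of the exponent for $k\ge3$ and $n\ge3$.

The Fourier arguments of~\cite{BSW,LSZ} use geometry special to pairs. The variety of commuting pairs is
irreducible, and its dimension exceeds the counting exponent by only $n-1$. The variety of commuting $k$-tuples
is reducible for $k,n\ge4$, and for $k=3$ and large $n$~\cite{Ger,Gur}. Its components have been classified only in
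small sizes~\cite{JS}. For $k,n\ge4$ the complex conjugates of one $V_\fa$ already sweep out a variety of dimension
$E+\alpha$. One therefore needs an exact saving, quadratic in $n$, over the dimension bound.
Our argument requires neither the components nor the dimension of the variety.

We use one result from~\cite{LSZ}, namely its Proposition~3.1 for $\slie_n$. For $n\ge3$ it says that
\begin{equation}\label{eq:LSZ}
 \#\{(X,Y)\in\slie_n(\Z)^2\text{ commuting, linearly independent, of norm}\le H\}\ll_n H^{d-1/(n+1)}.
\end{equation}

\head{Outline of the proof}
After removing traces, we may assume that $X_1$ is generic in the span of the tuple.
We choose the joint spectrum first, then $X_1$, and then the nilpotent parts of $X_2,\dots,X_k$.
A conjugacy class $O$ contains $O(H^{\frac12\dim O+\eps})$ integral matrices of norm at most $H$, uniformly in $O$.
This is the source of the large saving. The nilpotent parts are counted by dimension alone.
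The critical case is $k=4$. There we prove, for a nilpotent $m\times m$ matrix $J$, that
\[
 \tfrac12\dim O(J)+\dim\{\text{triples completing $J$ to a commuting quadruple in which $J$ is generic}\}\le m^2 .
\]
For $m\ge4$ the left side reaches $4\lfloor m^2/4\rfloor$ only if $J^2=0$, and this singles out the algebras $\fa_W$.
Tuples with a regular member are handled by successive minima and \eqref{eq:LSZ}.
Shearer's inequality reduces $k\ge5$ to $k=4$.

Section~\ref{sec:coeff} derives the corollaries, and Section~\ref{sec:sections} counts the tuples on the spaces
in $\mathscr V$. Section~\ref{sec:off} bounds the other tuples, using an inequality proved in Section~\ref{sec:geom}.
Section~\ref{sec:remarks} comments on the error term.

\section{The leading coefficient}\label{sec:coeff}
\begin{proof}[Proof of Corollary~\ref{cor:triples}]
We adapt the slicing of~\cite[\S2.2]{LSZ}. Represent $\ell$ by a primitive vector $u\in\Z^3$, and suppose that
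$j=\max_a|u_a|$ is attained at $a=1$. Projection to $X_1$ maps $V_\ell\cap M_n(\Z)^3$ onto a sublattice of index $j^d$
in $M_n(\Z)$. Its kernel consists of integral scalars in the other two places.
Let $X_1$ be uniform in the unit entry box, and let $2\rho$ be the difference between its largest and smallest
diagonal entries. The $c$ for which $(u_a/u_1)X_1+cI$ lies in the box form an interval of length $2(1-\rho|u_a|/j)$.
The contribution of $\ell$ to the coefficient of $L^{n^2+2}$ is therefore
\[
 j^{-d}\,\mathbb E\Big[\frac1{1-\rho}\prod_{a=1}^3\Big(1-\frac{\rho|u_a|}j\Big)\Big].
\]
This is homogeneous of degree $-d$ in $u$. We may thus sum over all nonzero $u$ modulo sign and divide by $\zeta(d)$.
Put $e=1-\rho$ and $T=j(1+e)$. The sum of $1-\rho|v|/j$ is $T+e$ over $|v|\le j$, and $T-e$ over $|v|<j$.
So the vectors with maximum $j$ contribute $j^{-d}$ times the mean of
\[
 \frac{(T+e)^3-(T-e)^3}{2e}=3j^2(1+e)^2+e^2 .
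\]
The coefficient is $3\,\mathbb E[(1+e)^2]\,\zeta(d-2)/\zeta(d)+\mathbb E[e^2]$.
Since $\rho$ is the range of $n$ independent uniform variables on $[0,1]$, we have
$\mathbb E[e]=2/(n+1)$ and $\mathbb E[e^2]=6/((n+1)(n+2))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
The integral points of $\fa_W$ form the tensor product of $W\cap\Z^n$ and $W^\perp\cap\Z^n$.
Both factors have covolume $\hgt(W)$, so
\begin{equation}\label{eq:htW}
 \hgt(\fa_W)=\hgt(W)^n .
\end{equation}
An integral matrix in $\Q I+\fa_W$ has an integral eigenvalue, and $I$ is orthogonal to $\fa_W$.
Hence the integral points of $\Q I+\fa_W$ have covolume $\sqrt n\,\hgt(W)^n$. Now apply \eqref{eq:coefficient}.
\end{proof}

\section{Counting tuples on the linear sections}\label{sec:sections}
Norms are Euclidean unless stated otherwise. The letter $\eta$ denotes a small positive number depending on $n,k$,
which may change from line to line, and $\eps>0$ is arbitrarily small. We use three standard facts.
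\begin{enumerate}[label=(L\arabic*)]
\item A normed lattice of bounded rank with successive minima $\lambda_1\le\lambda_2\le\cdots$ has
$O(\prod_i\max(1,R/\lambda_i))$ points of norm at most $R$. It has a \emph{reduced basis}, with norms $\asymp\lambda_i$.
For a Euclidean norm its covolume is $\asymp\prod_i\lambda_i$.
\item Let $R\ge\lambda_i$, and let a nonzero polynomial of bounded degree be given on the span of the first $i$ vectors
of a reduced basis. It is nonzero at $\gg\prod_{l\le i}(R/\lambda_l)$ lattice points of norm $O(R)$ in that span.
\item A complex affine variety of dimension $m$, defined in a fixed affine space by equations of bounded degree,
contains $O(R^m)$ integral points of norm at most $R$, for $R\ge1$.
\end{enumerate}
From now on a \emph{tuple} means a commuting tuple in $\slie_n(\Z)^k$ of norm $O(H)$, unless stated otherwise.
It is \emph{proportional} if its span has dimension at most one. It is \emph{square-zero} if $X_aX_b=0$ for all $a,b$,
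or equivalently if every matrix in its span has square zero.

\begin{proposition}\label{pr:off}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $n\ge4$, there are $O(H^{E_0-\eta})$ tuples which are neither proportional nor square-zero.
\item For $n\ge4$ and $\frac12\le D\le H$, there are $O(H^{k\alpha+\eps}D^{-1/\alpha})$ square-zero tuples
contained in no $\fa\in\mathfrak A$ with $\hgt(\fa)\le D$.
\item For $n=3$, there are $O(D^{4-\eta})$ planes $\fa\in\mathfrak A$ with $\hgt(\fa)\le D$.
\end{enumerate}
\end{proposition}
Heights are at least one, so (ii) with $D=\frac12$ bounds all square-zero tuples.
The proposition is proved in Section~\ref{sec:off}.

\subsection{Heights of the sections}
For primitive $u$ we have $\hgt(V_\ell)\asymp|u|^d$, and also $\hgt(V_\fa)\asymp\hgt(\fa)^k$.
Schmidt~\cite{Sch68} showed that $\Q^n$ has $O(T^n)$ subspaces of height at most $T$.
By \eqref{eq:htW}, the bound in (iii) therefore holds for $n\ge4$ too. Now $V_\ell\in\mathscr V$ forces $k\le4<d$,
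and $V_\fa\in\mathscr V$ forces $k\ge4$. Hence
\begin{equation}\label{eq:heightcount}
 \#\{V\in\mathscr V:\hgt(V)\le R\}\ll R^{1-\eta}.
\end{equation}
Since $\mu_V(B^k\cap V_\R)\asymp1/\hgt(V)$, the series \eqref{eq:coefficient} converges.
Its tail over $\hgt(V)>R$ is $O(R^{-\eta})$.

A nonzero proportional tuple is $(u_aX)_a$, with $u$ primitive, $X\in\slie_n(\Z)$ and $|u|\,|X|\ll H$.
The number of these with $|u|\ge T$ is
\begin{equation}\label{eq:proportional}
 \ll\sum_{T/2\le2^j\ll H}2^{jk}(H/2^j)^d\ll
 \begin{cases}H^dT^{k-d},&k<d,\\ H^k\log H,&k\ge d.\end{cases}
\end{equation}

\subsection{Summing the sections}
\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Proposition~\ref{pr:off}]
Put $R=H^{1/4}$ and $\mathscr V_R=\{V\in\mathscr V:\hgt(V)\le R\}$.
For $V\in\mathscr V_R$ the lattice $\Lambda^k\cap V$ has a fundamental cell of diameter $O(R)$,
while $B^k\cap V_\R$ is convex and contains a ball of radius $\gg1$ about $0$.
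So $V$ contains
\[
 \mu_V(B^k\cap V_\R)H^E\,(1+O(R/H))
\]
points of $(\Lambda\cap HB)^k$. Two distinct sections share $O(H^{E-1})$ points, by (L3).
By \eqref{eq:heightcount} the union of $\mathscr V_R$ therefore contributes
\[
 C^{(k)}_{\Lambda,B}H^E+O(R^2H^{E-1}+R^{-\eta}H^E).
\]

It remains to bound the points outside this union. Choose $q\ge1$ with $q\Lambda\subset M_n(\Z)$.
A matrix $X\in\Lambda$ is determined by $q\Tr X\in\Z$ and $q(nX-(\Tr X)I)\in\slie_n(\Z)$.
Commutation and membership in a section depend only on the second part, and the traces take $O(H^k)$ values.
So it suffices to show that $O(H^{E_0-\eta})$ tuples lie outside $\bigcup\mathscr V_R$.

For proportional tuples this follows from \eqref{eq:proportional}. If the $V_\ell$ belong to $\mathscr V$ we take
$T\asymp R^{1/d}$. If they do not, then $\max(d,k)<E_0$ and we take $T=1$.

Let $n\ge4$. By Proposition~\ref{pr:off}(i), only square-zero tuples remain. For $k=3$ we use (ii) with $D=\frac12$,
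since $3\alpha<d$. For $k\ge4$ we use (ii) with $D\asymp R^{1/k}$.

Let $n=3$. A tuple which is not proportional spans a plane $\fa\in\mathfrak A$, both of whose minima are $O(H)$.
Thus $\hgt(\fa)\ll H^2$, and $\fa$ contains $O((H^2/\hgt(\fa))^k)$ tuples. By (iii), the sum over all these planes
is $O(H^{8-\eta})$ if $k=3$. If $k\ge4$, the sum over $\hgt(\fa)\gg R^{1/k}$ is $O(H^{2k}R^{-\eta})$.
\end{proof}

\section{Estimates for the remaining tuples}\label{sec:off}
\subsection{Integral points in a conjugacy class}
\begin{proposition}\label{pr:class}
For $H\ge2$, a conjugacy class $O\subset M_n(\C)$ contains $O_{n,\eps}(H^{\frac12\dim O+\eps})$ integral matrices
of norm at most $H$. The constant does not depend on $O$.
\end{proposition}
For a fixed irreducible characteristic polynomial the order $H^{n(n-1)/2}$ is due to Eskin, Mozes and Shah~\cite{EMS}.
The question of uniformity is raised in~\cite{HOS}, and \cite{BGS,Hab,LSZ2} contain recent work on such counts.
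The proposition is only a tool here and we claim no priority for it. We include a proof because we need
every class, uniformly.

\begin{proof}
We may assume that $O$ contains an integral matrix. Let $f_1,\dots,f_r$ be its invariant factors,
with $f_{s+1}\mid f_s$ and $\deg f_s=n_s$, and put $\chi=\prod_sf_s$.
Cut $\{1,\dots,n\}$ into consecutive blocks of lengths $n_s$, with first elements $j_s$. Put
\[
 \mathcal I=\{(i,j):i\le j,\ i\notin\{j_1,\dots,j_r\}\}.
\]
The centralizer has dimension $\sum_s(2s-1)n_s$. Hence $|\mathcal I|=\binom{n+1}2-\sum_ssn_s=\frac12\dim O$.

\head{Markings}
Let $X\in O$ be integral of norm at most $H$. Put $W_0=0$. For $s=1,\dots,r$ choose a vector
$v_s\in\Z^n/(\Z^n\cap W_{s-1})$ with annihilator $(f_s)$, of length at most $c=c(n)$ in the quotient metric.
Define $W_s$ by $W_s/W_{s-1}=\Q[X]v_s$. A vector whose annihilator is the minimal polynomial generates
a direct summand. So $\Q^n/W_{s-1}$ has invariant factors $f_s,\dots,f_r$, and the condition on the annihilator
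excludes at most $n$ proper subspaces. The quotient lattice has minima at most one and covolume $1/\hgt(W_{s-1})$.
By (L2), for suitable $c$ there are $\gg\hgt(W_{s-1})$ choices for $v_s$.
Call $(v_1,\dots,v_r)$ a marking of $X$, and give it weight $\prod_s\hgt(W_{s-1})^{-1}$.
The markings of each $X$ have total weight $\gg1$, so it suffices to bound the total weight of all marked matrices.

The sequence $v_1,Xv_1,\dots,X^{n_1-1}v_1,v_2,Xv_2,\dots$ defines a full flag. Choose $\gamma\in\GL_n(\Z)$
whose $j$th column is a positive multiple of the $j$th term modulo the previous ones.
It is unique up to right multiplication by $U(\Z)$, where $U$ is the upper unipotent group.
Modulo $W_{s-1}$, the vector $v_s$ is $e_s$ times column $j_s$, for an integer $e_s\ge1$.
The integral matrix $Z=\gamma^{-1}X\gamma$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It vanishes below the subdiagonal. The entry $b_i=z_{i+1,i}$ is positive if $i$ and $i+1$ lie in the same
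block, and is zero otherwise.
\item Its characteristic polynomial is $\chi$, and rows $j_s,\dots,n$ of $f_s(Z)$ vanish for each $s$.
\end{enumerate}
Fix $b=(b_i)$ and $e=(e_s)$, and let $\mathcal Z$ be the set of integral matrices satisfying (a) and (b).
The marked matrix can be recovered from $(\gamma,Z)$.

For $Z\in\mathcal Z$, row $j_s$ is determined by the rows below it. Indeed, let $i$ be the last index of block $s$.
Row $i$ of $f_s(Z)$ is $b_{j_s}\cdots b_{i-1}$ times row $j_s$ of $Z$, plus an expression in the lower rows,
and it vanishes.

\head{Reduction}
Let $\delta\in U(\Z)$ act on $U(\R)\times\mathcal Z$ by $(u,Z)\mapsto(u\delta,\delta^{-1}Z\delta)$.
To each pair $i<j$ attach the coordinate $z_{i+1,j}$ if $b_i\ne0$, and the coordinate $u_{ij}$ if $b_i=0$.
The elementary matrix with entry $1$ in position $(i,j)$ adds $b_i$ or $1$, respectively, to this coordinate.
The only other coordinates it changes are attached to pairs $(i',j')$ with $i'<i$.
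Working upwards, we see that every orbit has a representative with
\[
 0\le z_{i+1,j}<b_i\quad(b_i\ne0),\qquad 0\le u_{ij}<1\quad(b_i=0).
\]
We count the possible $Z$ by choosing their rows from the bottom. If a prime $p$ divides $b_i\ne0$, then $Z$ is
block triangular modulo $p$. Its lower block, on the indices greater than $i$, has characteristic polynomial
dividing $\chi$ modulo $p$. So $z_{i+1,i+1}$ has at most $2^n$ values modulo $p$ once the lower rows are known.
The number of reduced $Z$ is thus at most
\begin{equation}\label{eq:reduced}
 \prod_{b_i\ne0}b_i^{\,n-i}\varrho(b_i),\qquad\varrho(m)=\prod_{p\mid m}\frac{2^n}p .
\end{equation}

\head{Volume}
Fix a compact neighbourhood $\Omega$ of $1$ in $\GL_n(\R)$ with $\Omega^{-1}\Omega\cap\GL_n(\Z)=\{1\}$.
The sets $\Omega\gamma\times\{Z\}$ belonging to distinct marked matrices embed disjointly in
$(\GL_n(\R)\times\mathcal Z)/U(\Z)$, and all have the same positive measure.
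Write a point of $\Omega\gamma$ as $\kappa\operatorname{diag}(y_1,\dots,y_n)u$, with $\kappa$ orthogonal, $y_j>0$ and $u\in U(\R)$.
Haar measure is $\prod_{i<j}(y_i/y_j)\,d\kappa\,d^\times y\,du$.
The $y_j$ are comparable to the Gram--Schmidt lengths of the columns of $\gamma$. Therefore
\begin{equation}\label{eq:iwasawa}
 y_1\cdots y_n\asymp1,\qquad e_sy_{j_s}\ll1,\qquad |(uZu^{-1})_{ij}|\ll Hy_j/y_i,
\end{equation}
and the weight of the marking is $\asymp\prod_s\prod_{j\ge j_s}y_j$.
These conditions are invariant under $U(\Z)$. They include $b_iy_{i+1}\ll Hy_i$.
Hence $y_j\ll H^n$, and so all of $y_j^{\pm1},b_i,e_s$ are $O(H^{O(1)})$.

Fix $y$, a reduced $Z$, and the $u_{ij}$ with $b_i=0$. Put $Z'=uZu^{-1}$. The identity $Z'u=uZ$ shows that
$z'_{i+1,j}+b_iu_{ij}$ depends only on $Z$, the rows of $u$ below row $i$, and the $z'_{i+1,l}$ with $l<j$.
By \eqref{eq:iwasawa} the remaining $u_{ij}$ lie in a set of volume
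\[
 \ll\prod_{(i,j)\in\mathcal I}\frac{Hy_j}{b_{i-1}y_i}.
\]
The factors $b_{i-1}$ cancel the powers of $b_i$ in \eqref{eq:reduced}. The powers of $y$ coming from the measure,
this volume and the weight multiply to
\[
 \prod_{i<j}\frac{y_i}{y_j}\prod_{(i,j)\in\mathcal I}\frac{y_j}{y_i}\prod_s\prod_{j\ge j_s}y_j
 =\prod_sy_{j_s}^{\,n-j_s+1}\ll\prod_se_s^{-1}.
\]
So the total weight is
$\ll H^{|\mathcal I|}(\log H)^n\sum_{b,e}\prod_{b_i\ne0}\varrho(b_i)\prod_se_s^{-1}$,
with all $b_i,e_s\ll H^{O(1)}$. This is $O(H^{|\mathcal I|+\eps})$, because
$\sum_m\varrho(m)m^{-\eps}=\prod_p\big(1+2^n/(p(p^\eps-1))\big)$ converges.
\end{proof}

\subsection{Joint spectra and the basic estimate}
The \emph{spectrum} of a tuple is its set of distinct joint eigenvalues $\theta_1,\dots,\theta_t\in\C^k$,
together with their multiplicities $n_1,\dots,n_t$. We count spectra by the tower argument of Schmidt~\cite{Sch95}.

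\begin{lemma}\label{le:spectra}
Tuples have $O(H^{\sigma+\eps})$ different spectra with $t$ points, where $\sigma=(t-1)\max(k,t/2+1)$.
\end{lemma}
\begin{proof}
The coordinate functions $\xi_1,\dots,\xi_k$ on the spectrum generate an \'etale $\Q$-algebra $K$ of dimension $t$.
Give $K$ the norm $\max_i|\xi(\theta_i)|$. The $\xi_a$ are elements of $\OO_K$ of norm $O(H)$.
They lie in the kernel of $\tau(\xi)=\sum_in_i\xi(\theta_i)$, and there are $O(1)$ possible forms $\tau$ on a given $K$.

Put $K_0=\Q$. As long as $K_{i-1}\ne K$, choose $\beta_i\in\OO_K\setminus K_{i-1}$ of least norm $\lambda_i$,
and put $K_i=K_{i-1}[\beta_i]$ and $\delta_i=\dim K_i-\dim K_{i-1}$. Then $1\le\lambda_i\ll H$ and $\sum_i\delta_i=t-1$.
Fix the $\delta_i$ and a dyadic range for each $\lambda_i$. Every element of $\OO_K\cap\ker\tau$ of norm less than
$\lambda_i$ lies in $K_{i-1}\cap\ker\tau$, a space of dimension $\dim K_{i-1}-1$.
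By (L1), a given $K$ allows $O(\prod_i(H/\lambda_i)^{k\delta_i})$ choices of $(\xi_a)$.

Let $K'$ be a field factor of $K_{i-1}$, above which $K_i$ has degree $e\le t$.
The extension is generated by $e\beta_i-\Tr\beta_i$, with the trace taken to $K'$.
This element has trace zero. The other coefficients of its characteristic polynomial are integers of $K'$
of norm $O(\lambda_i^j)$, for $2\le j\le e$. Nonzero algebraic integers have norm at least one, so there are
$O(\lambda_i^{[K':\Q](e-1)(e/2+1)})$ such polynomials. Since $\sum_{K'}[K':\Q](e-1)=\delta_i$,
there are $O(\lambda_i^{\delta_i(t/2+1)})$ choices of $K_i$ given $K_{i-1}$.
The product of all these bounds is $O(H^\sigma)$.
\end{proof}

For $c\in\C^k$ outside a hypersurface of bounded degree, the matrix $\sum_ac_aX_a$ is \emph{generic} in the following sense.
It separates the joint eigenvalues, and on each joint generalized eigenspace every power of its nilpotent part
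has the largest rank occurring in the complex span. These conditions are homogeneous in $c$.
So they hold for a bounded integral $c$ with $c_1=1$. Replacing $X_1$ by this combination preserves the span,
and changes norms and counts by bounded factors. \emph{We assume henceforth that $X_1$ is generic.}

For a nilpotent $J\in M_m(\C)$, with conjugacy class $O(J)$, define
\[
 \mathcal T(J)=\{Y:[J,Y]=0,\ \rk(J+sY)^j\le\rk J^j\text{ for all }s\in\C,\ j\ge1\}.
\]
Let $\mathcal C_j(J)$ be the variety of commuting $j$-tuples from $\mathcal T(J)$, and define the integer
\[
 F_k(J)=\tfrac12\dim O(J)+\dim\mathcal C_{k-1}(J).
\]
Let $J_i$ be the nilpotent part of $X_1$ on the $i$th joint generalized eigenspace. The spectrum and $X_1$
determine the semisimple parts of all the $X_a$. The nilpotent parts of $X_2,\dots,X_k$ lie in
$\prod_i\mathcal C_{k-1}(J_i)$. Moreover $\dim O(X_1)=2\sum_{i<j}n_in_j+\sum_i\dim O(J_i)$.
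Fix $t$, the $n_i$ and the Jordan types of the $J_i$. By Lemma~\ref{le:spectra}, Proposition~\ref{pr:class} and (L3),
the number of tuples with these data is $O(H^{\Theta+\eps})$, where
\begin{equation}\label{eq:basic}
 \Theta=(t-1)\max(k,t/2+1)+\sum_{i<j}n_in_j+\sum_iF_k(J_i).
\end{equation}
The following bounds for $F_k$ are proved in Section~\ref{sec:geom}.

\begin{proposition}\label{pr:geometry}
Let $J\in M_m(\C)$ be nilpotent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $J^2=0$ and $\rk J=r$, then $F_k(J)\le kr(m-r)$.
\item We have $F_3(J)\le m^2-1$, and $F_3(J)\le m^2-2$ if $m\ge3$.
\item We have $F_4(J)\le m^2$. If $m\ge4$ and $J^2\ne0$, then $F_4(J)<4\lfloor m^2/4\rfloor$.
\end{enumerate}
\end{proposition}

We also record two inequalities for $t<n$. If $v$ of the multiplicities equal one, then
\begin{equation}\label{eq:mult}
 \sum_{i<j}n_in_j\ge(t-1)(n-t/2),\qquad v+\sum_{i<j}n_in_j\ge(t-1)(n+1-t/2).
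\end{equation}
Indeed, replacing two multiplicities $p,q\ge2$ by $p+q-1,1$ lowers the sum by $(p-1)(q-1)\ge1$ and raises $v$ by one.
For $(n-t+1,1,\dots,1)$ both inequalities are equalities.

\subsection{Tuples with a regular member}
A matrix is \emph{regular} if its centralizer in $M_n$ has dimension $n$. Its \emph{type} is the list of
Jordan partitions of its distinct eigenvalues.

\begin{lemma}\label{le:irregular}
Fix a type which is neither regular nor scalar, and let $z$ be the dimension of the centralizer in $\slie_n$.
For $R\ge1$ there are $O(R^{\beta+\eps})$ matrices of this type and of norm at most $R$ in $\slie_n(\Z)$,
where $\beta=n^2-n+1-z$.
\end{lemma}
\begin{proof}
Let $2\nu=d-z$ be the dimension of the conjugacy class, so that $\beta=2\nu-n+2$.
By Proposition~\ref{pr:class}, it suffices to show that there are $O(R^{\nu-n+2})$ characteristic polynomials.
Let $t<n$ be the number of distinct eigenvalues. If $t=1$ there is one polynomial, and $\nu\ge n-1$.

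Let $t\ge2$, so that $\nu\ge\sum_{i<j}n_in_j$. The $t_m$ roots of multiplicity $m$ are the roots of a monic integral
polynomial. As the trace is zero, there are $O(R^\phi)$ possibilities, with $\phi=\sum_m\binom{t_m+1}2-1$.
If two different multiplicities occur, then $\phi\le\binom t2$, and \eqref{eq:mult} gives
$\nu-\phi\ge(t-1)(n-t)\ge n-2$. Otherwise $t\le n/2$ and $\nu\ge(t-1)n$, so
$\nu-\phi\ge(t-1)(n-1-t/2)\ge n-2$.
\end{proof}

\begin{lemma}\label{le:regular}
Let $n\ge4$ and $k\in\{3,4\}$. There are $O(H^{E_0-\eta})$ tuples which are not proportional and have $X_1$ regular.
\end{lemma}
\begin{proof}
The tuple lies in the centralizer $\fc$ of $X_1$ in $\slie_n(\Z)$. This lattice has rank $n-1$ and is determined by
any of its regular elements. Let $A_1,\dots,A_{n-1}$ be a reduced basis, with minima $\lambda_l$, and let $U_l$ be the span
of $A_1,\dots,A_l$. Let $j$ be least such that $U_j$ contains a regular matrix.
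Then $\lambda_2,\lambda_j\ll H$. Write $\min(\lambda_l,H)=H^{x_l}$, and fix $j$ and dyadic ranges for these numbers.

Suppose that $j=1$. Then $A_1$ determines $\fc$, and so does the independent pair $(A_1,A_2)$.
With $\delta=1/(n+1)$, \eqref{eq:LSZ} shows that there are $O(\min(\lambda_1^d,H^{d-\delta}))$ lattices.
Each contains $O((H/\lambda_1)^{k(n-1)})$ tuples. Since $d-k(n-1)\ge n-1$, the total is
\[
 \ll\min\big\{H^d(\lambda_1/H)^{n-1},\ H^{d-\delta}(H/\lambda_1)^{k(n-1)}\big\}\le H^{d-\delta/(k+1)}.
\]

Suppose that $j\ge2$, and put $i=\min(2,j-1)$. Fix the type of a generic element of $U_i$.
It is neither regular nor scalar, so Lemma~\ref{le:irregular} attaches numbers $\beta,z$ to it.
Consider the pairs $(A,X)$ in which $A$ has this type and norm $O(\lambda_i)$, while $X$ is regular, commutes with $A$
and has norm $O(\lambda_j)$. There are $O(\lambda_i^{\beta+\eps}\lambda_j^z)$ of them.
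By (L2), each $\fc$ contains $\gg\prod_{l\le i}(\lambda_i/\lambda_l)\prod_{l\le j}(\lambda_j/\lambda_l)$ such pairs,
and a pair determines $\fc$. So the number of tuples is $O(H^{\Psi+\eps})$, where
\[
 \Psi=\beta x_i+zx_j-\sum_{l\le i}(x_i-x_l)-\sum_{l\le j}(x_j-x_l)+k\sum_{l=1}^{n-1}(1-x_l).
\]
This is an affine function on the simplex $0\le x_1\le\dots\le x_{n-1}\le1$.
At the vertex where $x_l=0$ for $l\le q$ and $x_l=1$ for $l>q$, it equals
\[
 \beta+z+(k-2)q\quad(q<i),\qquad z+(k-1)q\quad(i\le q<j),\qquad kq\quad(q\ge j).
\]
We claim that each value is at most $n^2-n+k-1$. For the first use $q\le1$ and $\beta+z=n^2-n+1$.
For the third use $kq\le n(n-1)$. For the second, if $j=2$ then $q=1$ and $z\le(n-1)^2$.
If $j\ge3$, note that the centralizer of a regular matrix contains only finitely many lines of rank one matrices.
So a generic element of $U_2$ has no eigenspace of dimension greater than $n-2$. This gives $z\le(n-2)^2+3$,
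and $z+3(n-2)\le n^2-n+1$. The claim follows.
Finally $n^2-n+k-1<E_0$, for both $k=3$ and $k=4$.
\end{proof}

\subsection{Tuples without a regular member}
\begin{lemma}\label{le:nonregular}
Let $n\ge4$ and $k\in\{3,4\}$. There are $O(H^{E_0-\eta})$ tuples which are not square-zero and have $X_1$ not regular.
\end{lemma}
\begin{proof}
If $t=1$, then $X_1$ is nilpotent and $X_1^2\ne0$. By \eqref{eq:basic} and Proposition~\ref{pr:geometry},
$\Theta=F_k(X_1)<E_0$.

Let $2\le t\le n-1$. A simple eigenvalue has $F_k(J_i)=0$. Hence \eqref{eq:basic} and \eqref{eq:mult} give
$\Theta\le n^2-D-\Delta$, where
\[
 D=(t-1)\min(n-t,\ n+1-k-t/2)\in\Z,\qquad\Delta=\sum_{n_i\ge2}\big(n_i^2-F_k(J_i)\big)\ge0.
\]
We need $D+\Delta\ge2$, or just $D+\Delta\ge1$ when $k=4$ and $n$ is even.

If $k=3$, then $D>0$, and $\Delta\ge1$ by Proposition~\ref{pr:geometry}(ii).
Let $k=4$. The function $D$ is concave in $t$. Its values at $t=2$ and $t=n-1$ are $n-4$ and
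$(n-2)\min(1,(n-5)/2)$, so $D\ge2$ for $n\ge6$.

Let $n=4$ or $5$. Some $J_i$ is not regular. If $t=n-1$, it is the zero matrix of size two, so $\Delta\ge4$, while $D\ge-1$.
For $(n,t)=(4,2),(5,2),(5,3)$ we have $D=0,1,1$. In these cases Proposition~\ref{pr:geometry}(i) and (iii) give
$\Delta\ge1$, unless $n=5$ and that $J_i$ has Jordan type $(2,2)$.

In this last case $E_0=24$. The nilpotent parts of the tuple form a square-zero family on the four-dimensional
generalized eigenspace. So they have image in $\im J_i=\ker J_i$, and they vanish on this plane.
The tuple therefore lies in the five-dimensional rational space $\fb$ spanned by these four dimensions of maps and
by the semisimple part of $X_1$. Any generic element of $\fb$ determines $\fb$.
Such an element has a class of dimension $16$, which is determined by one integral eigenvalue.
So there are $O(R^{9+\eps})$ such elements of norm at most $R$, by Proposition~\ref{pr:class}.
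By (L2), there are $O(H^{9/4+\eps})$ spaces $\fb$ all of whose minima are at most $H^{1/4}$.
Each contains $O(H^{20})$ tuples. For the other spaces, each of the $O(H^{9+\eps})$ matrices $X_1$ extends in
$O(H^{3(5-1/4)})$ ways, by (L1). Both totals are $O(H^{24-3/4+\eps})$.
\end{proof}

\subsection{Completion of the estimates}
\begin{proof}[Proof of Proposition~\ref{pr:off}]
(ii) Put $r=\rk X_1$. If $r<\lfloor n/2\rfloor$, then \eqref{eq:basic} and Proposition~\ref{pr:geometry}(i) give
$O(H^{k(\alpha-1)+\eps})$ tuples. Let $r=\lfloor n/2\rfloor$ and $W=\sum_a\im X_a$. Then
$\im X_1\subset W\subset\ker X_1$, so $W$ is one of these two spaces, and the tuple lies in $\fa_W\in\mathfrak A$.
There are $O(H^{\alpha+\eps})$ choices of $X_1$. Since $\hgt(\fa_W)>D$, the largest minimum of $\fa_W$ is
$\gg D^{1/\alpha}$. So each further member has $O(H^\alpha D^{-1/\alpha})$ choices.

(i) For $k=3,4$ this is Lemmas~\ref{le:regular} and~\ref{le:nonregular}. Together with (ii) and \eqref{eq:proportional},
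the case $k=4$ shows that there are $O(H^{4\alpha+\eps})$ quadruples in all.
Let $k\ge5$. In a tuple counted by (i) we have $X_1^2\ne0$, by genericity. After permuting the other members,
we may assume that $X_1,X_2$ are independent. Let $S$ be the resulting set of tuples, and let $S_a$ be its projection to the
places $a,\dots,a+3$, read modulo $k$. Each place is covered four times, so Shearer's inequality~\cite{Shearer} gives
$|S|^4\le\prod_{a=1}^k|S_a|$. Here $|S_1|\ll H^{4\alpha-\eta}$ by the case $k=4$, and $|S_a|\ll H^{4\alpha+\eps}$ for all $a$.
Hence $|S|\ll H^{k\alpha-\eta}$.

(iii) Let $A_1,A_2$ be a reduced basis of $\fa\cap\slie_3(\Z)$, with minima in dyadic ranges $\lambda_1\le\lambda_2$.
If $A_1$ is regular, it determines $\fa$. With \eqref{eq:LSZ}, the number of such planes is
\[
 \ll\min(\lambda_1^8,\lambda_2^{8-1/4})\le(\lambda_1\lambda_2)^{4-1/16}.
\]
Otherwise $z=4$ and $\beta=3$ in Lemma~\ref{le:irregular}. Each plane has $\gg\lambda_2/\lambda_1$ bases
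$(A_1,A_2+cA_1)$ of comparable size. So there are $O(\lambda_1^{4+\eps}\lambda_2^3)$ such planes,
which is $O((\lambda_1\lambda_2)^{7/2+\eps})$. Now sum over $\lambda_1\lambda_2\ll D$.
\end{proof}

\section{Geometry of the nilpotent centralizer}\label{sec:geom}
It remains to prove Proposition~\ref{pr:geometry}. Levy, Ngo and \v Sivic~\cite{LNS} showed that the algebras $\fa_W$ give
the largest components of the variety of commuting nilpotent $k$-tuples, for $k\ge7$ and $n\ge4$.
Their argument also works inside nilpotent centralizers. We need an inequality valid for $k=4$,
in which the orbit is counted with half its dimension.

Suppose that $J$ has $m_l$ Jordan blocks of size $l$. Write $\C^m=\bigoplus_lM_l\otimes\C[x]/(x^l)$ with $\dim M_l=m_l$.
An $\slie_2$-triple $(J,h,J^-)$ grades the centralizer of $J$ as $\fe=\bigoplus_{i\ge0}\fe_i$.
The module maps $\C[x]/(x^l)\to\C[x]/(x^{l'})$ have the basis $1\mapsto x^j$, where $\max(0,l'-l)\le j<l'$,
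and this map has weight $2j+l-l'$. So the weight $i$ part $Y^i$ of $Y\in\fe$ has components
\[
 Y^i_{l'l}\in\Hom(M_l,M_{l'}),\qquad|l-l'|\le i\le l+l'-2,\quad i\equiv l+l'\pmod2.
\]
These multiply as block matrices, with the weights adding and components outside the stated range discarded.
We have $\fe_0=\bigoplus_l\operatorname{End}M_l$, and $\dim O(J)=m^2-c$, where
$c=\dim\fe=\sum_{l,l'}\min(l,l')m_lm_{l'}$.

\subsection{Lines in a nilpotent orbit}
\begin{lemma}\label{le:lines}
If $Y\in\mathcal T(J)$, then $Y^0=0$. The maps $p_l=Y^1_{l+1,l}$ and $q_l=Y^1_{l,l+1}$ satisfy
\begin{equation}\label{eq:preproj}
 \kappa_lq_lp_l=\kappa_{l-1}p_{l-1}q_{l-1}\qquad(l\ge1),
\end{equation}
where the $\kappa_l$ are nonzero constants and $p_0=q_0=0$. For any nonzero $\kappa_l$, these equations define a variety
$\mathcal L\subset\fe_1$ of dimension $\sum_lm_lm_{l+1}$.
\end{lemma}
\begin{proof}
For small $s$ the powers of $J+sY$ have the same ranks as those of $J$, so $J+sY\in O(J)$.
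The orbit map is a submersion, so $J+sY=\operatorname{Ad}(\exp(s\xi+s^2\xi'+\cdots))J$. This gives
\[
 Y=[\xi,J],\qquad2[\xi',J]+[\xi,Y]=0.
\]
By $\slie_2$-theory, the first equation implies that $Y^0=0$, that $\xi$ has weights at least $-1$,
and that its part of weight $-1$ is $-[J^-,Y^1]$. Pair the second equation with $\phi\in\fe_0$ under the trace form.
We obtain
\[
 \omega(Y^1,[\phi,Y^1])=0,\qquad\text{where }\omega(Y,Z)=\Tr([J^-,Y]Z).
\]
The form $\omega$ on $\fe_1$ is alternating, nondegenerate and invariant under $G_0=\prod_l\GL(M_l)$.
So it pairs $\Hom(M_l,M_{l+1})$ only with $\Hom(M_{l+1},M_l)$, by a nonzero multiple $\kappa_l$ of the trace.
Our condition becomes \eqref{eq:preproj}.

These equations say that $(\kappa_lq_l)_l$ annihilates the tangent space to the $G_0$-orbit of $(p_l)_l$.
A chain of linear maps is determined up to isomorphism by the ranks of its composites, so there are finitely many orbits.
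Thus $\mathcal L$ is a finite union of conormal bundles in the space of the $(p_l)$, which has dimension $\sum_lm_lm_{l+1}$.
(This is Lusztig's Lagrangian variety~\cite{Lus} in type $A$.)
\end{proof}
Consequently $\mathcal T(J)\subset\mathcal L\times\fe_{\ge2}$, a variety of dimension
\[
 w=c-\sum_lm_l^2-\sum_lm_lm_{l+1}.
\]
\begin{proof}[Proof of Proposition~\ref{pr:geometry}(i) and (ii)]
We have $F_k(J)\le\frac12(m^2-c)+(k-1)w$. If $J^2=0$, then $\frac12(m^2-c)=w=r(m-r)$, which proves (i). In general,
\[
 m^2-F_3(J)\ge\sum_l\frac{l^2-3l+4}2m_l^2+\sum_{l<l'}l(l'-3)m_lm_{l'}+2\sum_lm_lm_{l+1}
 \ge\sum_l\frac{l^2-3l+4}2m_l^2 .
\]
The last sum is at least one. It is at least two unless $J$ is a single block of size at most two.
\end{proof}

\subsection{The commutation equations}
For $k=4$ we must also use the fact that the other members commute with each other.
Put $g(a,b)=a^2-\max(a-b,0)^2$, and
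\[
 G=m_2m_3+g(m_2,m_4)+g(m_3,m_1)+g(m_4,m_1+m_3).
\]
\begin{lemma}\label{le:pairs}
We have $\dim\mathcal C_2(J)\le2w-G$. The inequality is strict if $m\ge4$, $m_3\ge1$ and all blocks have size two or three.
\end{lemma}
\begin{proof}
We use two standard facts. Replacing polynomial equations by their leading forms, for any positive degrees of the
variables, does not decrease the dimension of their zero set. The codimension of a closed cone is at least the
codimension of its intersection with a linear subspace, measured in that subspace.

Let $(Y,Z)\in\mathcal C_2(J)$. Fix $y=Y^1$ and $z=Z^1$ in $\mathcal L$, and write $p_l,q_l$ for the components of $y$.
The parts of $[Y,Z]=0$ of weights $3$, $4$ and $6$ are
\begin{gather*}
 [y,Z^2]+[Y^2,z]=0,\qquad[Y^2,Z^2]+[y,Z^3]+[Y^3,z]=0,\\
 [Y^3,Z^3]+[Y^2,Z^4]+[Y^4,Z^2]+[y,Z^5]+[Y^5,z]=0.
\end{gather*}
Give the coordinates of $Y^2$ degree $2$, those of $Z^2$ degree $3$, those of $Y^3$ and $Z^3$ degree $4$,
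and all others degree $1$. Then the fibre over $(y,z)$ has codimension in $\fe_{\ge2}\times\fe_{\ge2}$ at least that of the cone
\[
 [y,Z^2]=0,\qquad[Y^2,Z^2]=0,\qquad[Y^3,Z^3]=0.
\]
Set all variables equal to zero except the components $22,13,31$ of $Y^2$, the components $22,33,24,42,13,31$ of $Z^2$,
and the components $14,41,34,43$ of $Y^3$ and $Z^3$. The equations then include
\begin{gather}
 Z^2_{42}Y^2_{22}=0,\qquad Y^2_{22}Z^2_{24}=0,\label{eq:24}\\
 Y^2_{31}Z^2_{13}-Z^2_{31}Y^2_{13}=0,\label{eq:13}\\
 \textstyle\sum_{l=1,3}(Y^3_{4l}Z^3_{l4}-Z^3_{4l}Y^3_{l4})=0,\label{eq:44}\\
 p_2Z^2_{22}-Z^2_{33}p_2=*,\qquad q_2Z^2_{33}-Z^2_{22}q_2=*.\label{eq:23}
\end{gather}
The first three lines involve disjoint sets of variables. Neither they nor the terms $*$ involve $Z^2_{22}$ or $Z^2_{33}$.

Stratifying by the rank $\rho$ of $Y^2_{22}$ shows that \eqref{eq:24} has codimension
\[
 \min_{0\le\rho\le m_2}\big((m_2-\rho)^2+2\rho m_4\big)=g(m_2,m_4).
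\]
Each of \eqref{eq:13} and \eqref{eq:44} has the form $PQ=0$, with $P$ of size $a\times2b$ and $Q$ of size $2b\times a$.
Stratifying by the rank of $P$ gives the codimension
\[
 \min_{0\le\rho\le\min(a,2b)}\big((a-\rho)(2b-\rho)+\rho a\big)=g(a,b).
\]
Here $(a,b)$ is $(m_3,m_1)$ and $(m_4,m_1+m_3)$, respectively. As linear equations in $Z^2_{22}$ and $Z^2_{33}$,
the system \eqref{eq:23} has rank $o(y)$, the dimension of the orbit of $(p_2,q_2)$ under $\GL(M_2)\times\GL(M_3)$.
So the fibre has codimension at least $G-m_2m_3+o(y)$.

By \eqref{eq:preproj} we have $q_1p_1=0$, so $p_1q_1$ and hence $q_2p_2$ are nilpotent.
Thus $(p_2,q_2)$ is a nilpotent odd operator on $M_2\oplus M_3$. Such operators form finitely many orbits,
by the graded Jordan normal form. For fixed $(p_2,q_2)$, the leading forms of \eqref{eq:preproj} are the same equations for
the two chains $M_1,M_2$ and $M_3,M_4,\dots$. By Lemma~\ref{le:lines} they define a variety of dimension
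$\dim\mathcal L-m_2m_3$. Therefore the $y\in\mathcal L$ with $o(y)=o$ form a set of dimension at most
$\dim\mathcal L-m_2m_3+o$. Adding $\dim\mathcal L$ for $z$, and the dimension of the fibre, gives $2w-G$.

Under the additional hypotheses $G=m_2m_3$. If $m_2=0$, then $m_3\ge2$ and $w=\dim\fe_{\ge2}$.
The equation $[Y^2,Z^2]=0$ is nontrivial, so the inequality is strict. Let $m_2\ge1$.
The pairs with $y=z=0$ have dimension at most $2w-2m_2m_3$. For the others we may assume by symmetry that $y\ne0$.
Fix $Y$ and $z$. The equation of weight $3$ imposes $o(y)$ conditions on $Z^2$. The $33$ component of the equation of weight $4$
then imposes at least one condition on $Z^3$, through the term $p_2Z^3_{23}-Z^3_{32}q_2$.
This lowers the previous bound by one.
\end{proof}

\subsection{The inequality for quadruples}
\begin{proof}[Proof of Proposition~\ref{pr:geometry}(iii)]
Transcendence degree is submodular. So twice the dimension of an irreducible variety of triples is at most the sum of the
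dimensions of its three projections to pairs. Hence $\dim\mathcal C_3(J)\le\frac32\dim\mathcal C_2(J)\le3w-\frac32G$, and
\[
 m^2-F_4(J)\ge\sum_l\frac{(l-2)(l-3)}2m_l^2+\sum_{l<l'}l(l'-5)m_lm_{l'}+3\sum_lm_lm_{l+1}+\frac32G.
\]
The terms involving only sizes at most four, apart from $\frac32G$, add up to
\[
 m_1^2+m_4^2-2m_1m_3-m_1m_4-m_2m_3-2m_2m_4 .
\]
The other terms are nonnegative. Put $g^*(a,b)=\frac32g(a,b)-2ab+b^2$. We obtain $m^2-F_4(J)\ge\Sigma$, where
\begin{align*}
 \Sigma&=S+\tfrac12m_2m_3+3\sum_{l\ge5}m_l^2,\\
 S&=g^*(m_2,m_4)+g^*(m_3,m_1)+\tfrac32g(m_4,m_1+m_3)-m_1m_4 .
\end{align*}
Now $g^*(a,b)$ equals $ab-\frac12b^2$ for $a\ge b$, and $\frac12a^2+(b-a)^2$ for $a\le b$.
In both cases $g^*(a,b)\ge b^2/3$. Also $g(a,b)\ge a\min(a,b)$. Therefore
\[
 S\ge\tfrac13(m_1^2+m_4^2)+\tfrac32m_4\min(m_4,m_1+m_3)-m_1m_4 .
\]
If $m_1\ge m_4$, minimizing over $m_1$ gives $S\ge\frac{13}{12}m_4^2$. If $m_1<m_4$, then $S\ge\frac13m_4^2$,
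and $S\ge\frac13m_4^2+\frac32m_4$ when also $m_3\ge1$. In particular $\Sigma\ge0$, which proves $F_4(J)\le m^2$.

Let $m\ge4$ and $J^2\ne0$. We must show that $m^2-F_4(J)$ exceeds $0$ for even $m$, and exceeds $1$ for odd $m$.
If some block has size at least five, then $\Sigma\ge3$. Assume that there is no such block.

If $m_4\ge1$, the bounds above give $S>1$, except when $m_4=1$ and $m_1=m_3=0$. In that case $m$ is even and $S>0$.

If $m_4=0$, then $m_3\ge1$. For $m_1\ge2$ we have $S\ge\frac43$.
For $m_1=1$ we have $S=m_3-\frac12$. This exceeds one unless $m_3=1$, and then $m$ is even and $S>0$.
For $m_1=0$ the strict form of Lemma~\ref{le:pairs} applies, and gives $m^2-F_4(J)\ge\Sigma+\frac32$.
\end{proof}

\section{Remarks on the error term}\label{sec:remarks}
We have made no attempt to optimize $\eta$. The estimate \eqref{eq:LSZ} enters only when the shortest vector
of a centralizer lattice is regular, in Lemma~\ref{le:regular} and Proposition~\ref{pr:off}(iii).
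In those two places the bound $\lambda_1^d$ alone would still give $N^{(k)}_{\Lambda,B}(H)\ll H^{E+\eps}$.
So the exponent in Theorem~\ref{th:main} is obtained without Fourier analysis, and \eqref{eq:LSZ} serves to isolate
the main term.

We have not determined how many tuples lie outside the sections. For $k=3$ there are $\gg H^{n^2-2n+6}$ of them.
To see this, take block diagonal matrices with blocks of sizes $n-1$ and $1$, whose larger blocks are proportional
modulo scalars.

The hypothesis $n\ge3$ cannot be dropped. For $n=2$ every traceless commuting tuple is proportional,
and the sum in \eqref{eq:proportional} has the true order of magnitude. The count is then of order $H^{2k}$ for $k\ge4$,
as the formula for $E$ predicts. For $k=3$ it is of order $H^6\log H$, because the series over slopes diverges.
The same logarithm appears in Katznelson's count of square matrices of fixed rank~\cite{Kat}.

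\begin{thebibliography}{99}
\bibitem{BGS} T. Browning, F. Gundlach and W. Sawin, \emph{Counting matrices with given characteristic polynomial}, arXiv:2610.18226.
\bibitem{BSW} T. Browning, W. Sawin and V. Y. Wang, \emph{Pairs of commuting integer matrices}, Math. Ann. 393 (2025), 1863--1880.
\bibitem{CM} J. Chapman and A. Mudgal, \emph{On commuting integer matrices}, arXiv:2504.15839.
\bibitem{Shearer} F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A 43 (1986), 23--37.
\bibitem{EMS} A. Eskin, S. Mozes and N. Shah, \emph{Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math. 143 (1996), 253--299.
\bibitem{Ger} M. Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. 73 (1961), 324--348.
\bibitem{Gur} R. M. Guralnick, \emph{A note on commuting pairs of matrices}, Linear Multilinear Algebra 31 (1992), 71--75.
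\bibitem{Hab} P. Habegger, \emph{Counting integral matrices with given cubic characteristic polynomial}, arXiv:2610.34973.
\bibitem{HOS} P. Habegger, A. Ostafe and I. E. Shparlinski, \emph{Integer matrices with a given characteristic polynomial and multiplicative dependence of matrices}, arXiv:2203.03880.
\bibitem{JS} J. Jelisiejew and K. \v Sivic, \emph{Components and singularities of Quot schemes and varieties of commuting matrices}, J. Reine Angew. Math. 788 (2022), 129--187.
\bibitem{Kat} Y. R. Katznelson, \emph{Integral matrices of fixed rank}, Proc. Amer. Math. Soc. 120 (1994), 667--675.
\bibitem{LNS} P. D. Levy, N. V. Ngo and K. \v Sivic, \emph{Commuting varieties and cohomological complexity}, arXiv:2105.07918.
\bibitem{LSZ} C. Luo, X. Song and Y. Zeng, \emph{Commuting pairs in lattices of reductive Lie algebras}, arXiv:2611.17568.
\bibitem{LSZ2} C. Luo, X. Song and Y. Zeng, \emph{Invariant flags and integral matrices with prescribed characteristic polynomial}, arXiv:2611.23031.
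\bibitem{Lus} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991), 365--421.
\bibitem{Sch68} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.
\bibitem{Sch95} W. M. Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque 228 (1995), 189--195.
\bibitem{Schur} I. Schur, \emph{Zur Theorie der vertauschbaren Matrizen}, J. Reine Angew. Math. 130 (1905), 66--76.
\end{thebibliography}
\end{document}
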